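# Reset words of length (1/8 + o(1))n³ and a subquadratic triple rendezvous time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every synchronizing automaton with $n$ states has a reset word of length at most $(1/8+o(1))n^3$. The best previous leading coefficient was $0.1654$, and the classical Pin–Frankl bound gives $1/6$. We also prove that some three states can always be merged by a word of length $O(n^{7/4}\log^{3/4}n)$. All previous bounds on this triple rendezvous time were quadratic.

## 1. Introduction

An automaton consists of a set $Q$ of $n$ states and a finite alphabet whose letters act as maps $Q\to Q$. Words act on the right. The *rank* of a word $w$ is $|Qw|$. A word $w$ *compresses* $I\subseteq Q$ if $|Iw|<|I|$, and *merges* $I$ if $|Iw|=1$. A word that merges $Q$ is a *reset word*, and an automaton with a reset word is *synchronizing*.

**Reset words.** Černý's conjecture [5] asserts that a synchronizing automaton has a reset word of length at most $(n-1)^2$. Pin and Frankl [6, 11] proved the bound $(n^3-n)/6$ in 1982–83. Szykuła [13] lowered the leading coefficient to about $0.1664$, and Shitov [12] lowered it to about $0.1654$. This is the best bound recorded in the 2026 survey [14].

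A bound with coefficient $7/48\approx0.1458$ was announced by Trahtman, but its proof relied on a false lemma [8]. That coefficient would follow from the conjectured linear bound on avoiding words [14]. We obtain a smaller coefficient unconditionally.

**Theorem 1.** *Every synchronizing automaton with $n$ states has a reset word of length at most $(1/8+o(1))n^3$.*

**Rendezvous times.** The *triple rendezvous time* is the length of a shortest word that merges some three distinct states. Gonze and Jungers [7] bounded it by approximately $0.1545n^2+O(n)$, which is the best bound recorded in [14]. Behague and Johnson [2] gave a combinatorial proof of a quadratic bound, extended it to four and five states, and conjectured a linear bound for triples. There are automata with triple rendezvous time $\lfloor4n/3\rfloor$ [1]. We prove the first subquadratic upper bound.

**Theorem 2.** *In every synchronizing automaton with $n\ge3$ states, some three distinct states are merged by a word of length $O(n^{7/4}\log^{3/4}n)$.*

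Both bounds are independent of the alphabet size. We do not prove a subcubic bound for reset words or the conjectured linear bound for triples.

**Outline.** For Theorem 1, we choose a short word whose image $S$ cannot be shrunk much by other words of comparable length. These words act on $S$ almost as a transitive permutation group does. This allows an uncrossing argument modelled on Kemperman's transform [10] and Hamidoune's method of atoms [9] in additive combinatorics. It shows that if a large subset of $S$ is hard to compress, then each state can be merged quickly with only a limited number of others in $S$. A count of pairs then bounds the compression time.

For Theorem 2, we compare an upper and a lower bound on the number of quickly mergeable pairs that survive a random word.

## 2. Preliminaries

All error terms are uniform over automata and over their subsets.

**Reduction to strongly connected automata.** A synchronizing automaton has a unique sink component. This component is itself a strongly connected synchronizing automaton, and each state can be sent into it by fewer than $n$ letters.

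Sending all states into it costs at most $n^2$ letters, so Theorem 1 reduces to the sink component. So does Theorem 2, if that component has at least three states. If it has at most two, then any three states can be merged by at most $3n+1$ letters.

From now on, the automaton is strongly connected and synchronizing, and $n$ is large.

**Levels.** The *level* $\ell(x,y)$ is the length of a shortest word merging $\{x,y\}$. Thus $\ell(x,x)=0$, and

$$\ell(xw,yw)\ge \ell(x,y)-|w|. \tag{1}$$

In particular, each letter lowers the level of a pair by at most one.

The next lemma is due to Berlinkov and Szykuła [3, Section 2]. We include a proof.

**Lemma 3.** *For every word $u$, the set $Qu$ is merged by a product of words of the form $wu$ with $|w|<n$.*

*Proof.* Put $S=Qu$. Consider the Markov chain $x\mapsto xwu$ on $S$, where $w$ is uniform among the words of length less than $n$. By strong connectivity it is irreducible, so it has a positive stationary distribution $\pi$.

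Among the subsets of $S$ merged by products of the stated form, choose $F$ maximizing $\pi(F)$. Each set $F_w=\{x\in S:xwu\in F\}$ with $|w|<n$ is empty or is also merged by such a product. By stationarity, the average of $\pi(F_w)$ is $\pi(F)$. Hence $\pi(F_w)=\pi(F)$ whenever $|w|<n$.

Write $\pi w\in\mathbb R^Q$ for the image of $\pi$ under $w$. We have shown that the linear functional

$$\xi\longmapsto \xi(Fu^{-1})-\pi(F)\,\xi(Q)$$

vanishes on $\pi w$ for $|w|<n$. The spaces $\operatorname{span}\{\pi w:|w|\le i\}$ increase strictly until they stabilize, so they stabilize by $i=n-1$. The functional therefore vanishes on every $\pi w$. Taking a reset word that ends in $Fu^{-1}$ gives $\pi(F)=1$, so $F=S$. ∎

## 3. A word of nearly minimal rank

Let $R(t)$ be the least rank of a word of length at most $t$. Put

$$k=\lfloor \tfrac12\log_3 n\rfloor,\qquad g=n/k=o(n).$$

There is an integer $0\le j<k$ with $R(3^jn)-R(3^{j+1}n)\le g$. Fix a word $u$ of length at most $3^jn$ and rank $R(3^jn)$. Throughout Sections 3–5, write

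$$S=Qu,\qquad r=|S|,\qquad L=n+|u|\le n^{3/2}.$$

A *step* is a word $wu$ with $|w|<n$. Steps have length at most $L$, map $S$ into $S$, and have the following properties.

* **(P1)** For all $x,z\in S$, some step sends $x$ to $z$.
* **(P2)** For every $Y\subseteq S$ and every step $v$, we have $|Yv|\ge |Y|-g$.
* **(P3)** Some product of steps merges $S$.

Property (P1) follows from strong connectivity, and (P3) is Lemma 3. For (P2), note that $|uv|\le3^{j+1}n$. Hence $|Y|-|Yv|\le|S|-|Sv|\le g$.

For $x\in S$, define

$$\deg_t(x)=|\{y\in S\setminus\{x\}:\ell(x,y)\le t\}|.$$

A *frame* is a set $Sv'$, where $v'$ is any prefix of a step, including the empty prefix and the whole step. By (P2), each frame has at least $r-g$ states.

A single state of small degree controls the degrees in all frames.

**Lemma 4.** *Suppose that $\deg_t(x)\le D$ for some $x\in S$. Then for every frame $X$ and every $z\in X$, at most $D+g$ states $y\in X\setminus\{z\}$ satisfy $\ell(z,y)\le t-2L$.*

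*Proof.* Suppose there are $m$ such states, and write $X=Sv'$. Choosing preimages in $S$ under $v'$ gives a state $z_0\in S$ and $m$ other states of $S$, each at level at most $t-L$ with $z_0$.

Choose a step $v$ with $xv=z_0$. By (P2), at least $m-g$ of those states lie in $Sv$. Choosing a preimage in $S$ for each gives $\deg_t(x)\ge m-g$. ∎

## 4. The uncrossing argument

This section contains the main step towards Theorem 1.

**Proposition 5.** *Let $I\subseteq S$ be nonempty, and suppose that $\ell(x,y)>T$ for all distinct $x,y\in I$. Put $T'=T-2kL$. Then some $x\in S$ satisfies*

$$\deg_{T'}(x)\le\max(r-2|I|,0)+o(n).$$

Every state of $I$ trivially has degree at most $r-|I|$. The gain is the factor $2$.

*Proof.* Fix $0<\varepsilon<1$, and suppose that

$$\deg_{T'}(x)>\max(r-2|I|,0)+4\varepsilon n\qquad\text{for every }x\in S. \tag{2}$$

We derive a contradiction when $n$ is large in terms of $\varepsilon$. Within this proof, error terms may depend on $\varepsilon$.

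Call a pair $(A,B)$ of nonempty subsets of $S$ *$t$-separated* if $\ell(a,b)>t$ whenever $a\in A$, $b\in B$ and $a\ne b$. The two sets may overlap. In particular, $(I,I)$ is $T$-separated. By (2), every $T'$-separated pair satisfies

$$|A|,\ |B|\le 2|I|-4\varepsilon n. \tag{3}$$

**An extremal pair.** Define

$$\Phi(A,B)=|A|+|B|+\frac{\varepsilon}{n}\bigl(|B|-|A|\bigr)^2.$$

Let $\Phi^*(t)$ be its maximum over $t$-separated pairs. This function is nonincreasing and takes values in $[0,3n]$. Hence some $t\in\{T,T-2L,\dots,T'+2L\}$ satisfies

$$\Phi^*(t-2L)\le\Phi^*(t)+3g. \tag{4}$$

Choose a $t$-separated pair $(A,B)$ attaining $\Phi^*(t)$, with $|A|\le|B|$. Since $\Phi(A,B)\ge\Phi(I,I)$, we have $|A|+|B|\ge2|I|-\varepsilon n$. Together with (3), this gives

$$2|B|\ge2|I|-\varepsilon n,\qquad |B|\ge|A|\ge3\varepsilon n. \tag{5}$$

A *translate* is a pair $(Av,Bv)$, where $v$ is a product of one or two steps. By (1), every translate is $(t-2L)$-separated. By (P2), each of its two sets has lost at most $2g$ states. Thus both sets have size at least $2\varepsilon n$, and

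$$\Phi(Av,Bv)\ge\Phi^*(t)-8g. \tag{6}$$

**Claim 1.** *If translates $(A_1,B_1)$ and $(A_2,B_2)$ satisfy $A_1\cap A_2\ne\varnothing$, then*

$$|A_1\triangle A_2|+|B_1\triangle B_2|=o(n).$$

The pair $(A_1\cap A_2,B_1\cup B_2)$ is $(t-2L)$-separated. By (3) and (5),

$$|B_1\cup B_2|\le2|I|-4\varepsilon n<2|B|-4g\le|B_1|+|B_2|.$$

Hence $B_1\cap B_2\neq\varnothing$, and $(A_1\cup A_2,B_1\cap B_2)$ is also $(t-2L)$-separated.

Put $e_i=|B_i|-|A_i|$ and

$$p=|A_1\setminus A_2|+|B_2\setminus B_1|,\qquad q=|A_2\setminus A_1|+|B_1\setminus B_2|.$$

Then $q-p=e_1-e_2$, so $|p-q|\le4g$. The two new pairs have the same total size as the two translates. Their size differences are $e_1+p$ and $e_2-p$, and

$$(e_1+p)^2+(e_2-p)^2=e_1^2+e_2^2+2pq.$$

So their total $\Phi$-value exceeds that of the two translates by $2\varepsilon pq/n$. By (4) and (6),

$$2\varepsilon pq/n\le22g.$$

Thus $pq=o(n^2)$ and $|p-q|=o(n)$. It follows that $p+q=o(n)$, proving Claim 1.

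**Claim 2.** *The sets $Av$, with $v$ a step, intersect pairwise.*

Call $(x_1,x_2)$ *split* if there are steps $v_1,v_2$ with

$$x_1\in Av_1,\qquad x_2\in Av_2,\qquad Av_1\cap Av_2=\varnothing.$$

We show that any step $v$ sends a split pair to a split pair. Applying (P2) to $Av_1\cup Av_2$ gives

$$|Av_1v\cap Av_2v|\le g.$$

By (P1), there are steps $v_i'$ with $x_iv\in Av_i'$. The set $Av_i'$ meets $Av_iv$, so by Claim 1 they differ in $o(n)$ states. Consequently $|Av_1'\cap Av_2'|=o(n)$. Both $Av_1'$ and $Av_2'$ have at least $2\varepsilon n$ states, so Claim 1 forces them to be disjoint. Thus $(x_1v,x_2v)$ is split.

The two states of a split pair are distinct, so no product of steps merges a split pair. By (P3), there are no split pairs. This proves Claim 2.

**Conclusion.** Fix a step $v_0$, and put $B_0=Bv_0$. By the two claims, $|Bv\triangle B_0|=o(n)$ for every step $v$.

Every $z\in S$ lies in $Av$ for some step $v$. Since $(Av,Bv)$ is $T'$-separated, only $o(n)$ states $b\in B_0$ satisfy $\ell(z,b)\le T'$. Summing over $z$ gives

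$$\sum_{b\in B_0}\deg_{T'}(b)=o(n^2).$$

As $|B_0|\ge2\varepsilon n$, this contradicts (2). ∎

## 5. Proof of Theorem 1

### 5.1. A lemma on graphs

We use the following case of Bollobás's set-pair inequality [4]. Suppose that sets $E_i,C_i$ satisfy $|E_i|=2$ and $|C_i|\le c$, and that $E_i\cap C_j=\varnothing$ exactly when $i=j$. Then there are at most $\binom{c+2}{2}$ indices.

**Lemma 6.** *Let $H$ be a graph on $n=m+d$ vertices. Suppose that each edge $e$ lies in a set $X_e$ of at least $m$ vertices such that $H[X_e]$ has maximum degree at most $\Delta$. Then:*

1. $|E(H)|\le\frac12 n(d+\Delta)$.
2. $|E(H)|\le\frac12\bigl(d^2+n\Delta+(d+2\Delta)\,dm/n\bigr)$.
3. *If $\Delta=o(n)$, then* $|E(H)|\le\frac12d^2+o(n^2)$.

*Proof.* We may assume that $H$ has an edge. For each edge $xy$, the hypothesis gives

$$\deg x\le d+\Delta,\qquad |N(x)\cup N(y)|\le d+2\Delta.$$

The first inequality proves part 1.

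For part 2, fix a set $X$ of exactly $m$ vertices that induces maximum degree at most $\Delta$. Let $Y$ be its complement, and let $\beta$ be the number of edges between $X$ and $Y$. Each such edge $xy$, with $x\in X$, satisfies

$$|N(x)\cap Y|+|N(y)\cap X|\le d+2\Delta.$$

If $\beta>0$, summing over these edges and applying Cauchy–Schwarz gives

$$\beta^2/m+\beta^2/d\le\beta(d+2\Delta).$$

So in all cases $\beta\le(d+2\Delta)dm/n$. Summing degrees gives $2|E(H)|\le d(d+\Delta)+m\Delta+\beta$, which proves part 2.

For part 3, put $\lambda=(n/(\Delta+1))^{1/4}$, so that $\lambda\to\infty$. Form a random set $Z$ by including each vertex independently with probability $\lambda/n$. Call an edge $e\subseteq Z$ *good* if it is the only edge inside $Z\cap X_e$ and

$$|Z\setminus X_e|\le d\lambda/n+\lambda^{2/3}.$$

Condition on $e\subseteq Z$. The expected number of other edges inside $Z\cap X_e$ is at most $2\Delta\lambda/n+\Delta\lambda^2/(2n)=o(1)$. The variable $|Z\setminus X_e|$ has mean at most $d\lambda/n$ and variance at most $\lambda$. Hence $e$ is good with conditional probability $1-o(1)$.

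The pairs $(e,Z\setminus X_e)$, for good edges $e$, satisfy the hypotheses of Bollobás's inequality. Taking expectations yields

$$(1-o(1))\,|E(H)|\,\frac{\lambda^2}{n^2}\le\frac12\left(\frac{d\lambda}{n}+\lambda^{2/3}+2\right)^2.$$

This proves part 3. ∎

### 5.2. Compressing a subset

Put $\rho=r/n$ and $\delta=1-\rho$. Define

$$c(\sigma)=\begin{cases}
\frac12-\sigma, & 0\le\sigma<\rho/4,\\[2pt]
\frac12-\sigma-\delta\rho\,(2\sigma-\rho/2), & \rho/4\le\sigma<\rho/2,\\[2pt]
\delta^2/2, & \rho/2\le\sigma\le\rho.
\end{cases}$$

**Proposition 7.** *Every $I\subseteq S$ with $|I|=\sigma n\ge2$ is compressed by a word of length at most $(c(\sigma)+o(1))n^2$.*

*Proof.* Let $T+1$ be the length of a shortest word compressing $I$, and put

$$T''=T-2(k+1)L=T-o(n^2).$$

We may assume that $T''\ge1$. Let $H$ be the graph on $Q$ whose edges are the pairs that lie in a common frame and have level between $1$ and $T''$.

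By (P3), some product of steps merges two given states of $I$. Follow this pair letter by letter. It always lies in a frame. Its level starts above $T$, ends at $0$, and falls by at most one per letter. It therefore takes each of the values $1,\dots,T''$. Pairs at different levels are distinct, so

$$T''\le|E(H)|.$$

By Proposition 5 and Lemma 4, the subgraph of $H$ induced on any frame has maximum degree at most $(D+o(1))n$, where $D=\max(\rho-2\sigma,0)$. Each frame omits at most $(\delta+o(1))n$ states. So Lemma 6 applies.

If $\sigma\ge\rho/2$, part 3 of that lemma gives the result. If $\sigma<\rho/2$, parts 1 and 2 bound $|E(H)|/n^2$, up to $o(1)$, by

$$\frac{\delta+D}{2}=\frac12-\sigma$$

and by

$$\frac{\delta^2+D+(\delta+2D)\delta\rho}{2}=\frac{\delta+D}{2}-\delta\rho\left(\frac\rho2-D\right),$$

respectively. Since $\rho/2-D=2\sigma-\rho/2$, these give the two remaining cases. ∎

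### 5.3. Summing the costs

Apply $u$ to $Q$. Then repeatedly compress the current set using Proposition 7, and apply $u$ to return to $S$. Each size from $2$ to $r$ is compressed at most once. The copies of $u$ contribute at most $n^{5/2}$ letters in total. We obtain a reset word of length at most

$$\left(\int_0^\rho c(\sigma)\,d\sigma+o(1)\right)n^3.$$

Direct integration gives

$$\int_0^\rho c(\sigma)\,d\sigma=\frac{1-\delta^2}{8}-\frac{\delta\rho^3}{16}+\frac{\rho\delta^2}{4}
=\frac18-\frac{\delta}{16}\Bigl(\rho^3-2(1-\rho)(2\rho-1)\Bigr).$$

The expression in parentheses is clearly nonnegative for $\rho\le1/2$. For $\rho\ge1/2$, we have $\rho^3\ge\rho^2/2$, so it is at least

$$\tfrac92\rho^2-6\rho+2=\tfrac12(3\rho-2)^2\ge0.$$

The integral is therefore at most $1/8$. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

This section uses only Section 2, and its notation is independent of Sections 3–5. Put

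$$K=\lceil4\log_2n\rceil,\qquad T=\lceil Cn^{7/4}K^{3/4}\rceil,$$

where $C$ is a large absolute constant. Suppose, for a contradiction, that no word of length at most $3T$ merges three states.

Call a pair of distinct states an *edge* if its level is at most $2T$. The assumption implies the following.

**(F)** *If $|w|\le T$, every state has at most two preimages under $w$. A state with two preimages forms no edge with a state of $Qw$.*

We use the parameters

$$s=\left\lfloor\frac{T}{48nK}\right\rfloor,\qquad M=12s,\qquad N=2KM,\qquad b=\left\lceil\frac{64n^2}{T}\right\rceil.$$

For large $n$, we have $1\le s\le n$, $b\le N$ and $2nN\le T$.

### 6.1. The random word

For all states $x,y$, fix a shortest word $w_{x,y}$ sending $x$ to $y$. For each $x$, fix a set $Z_x$ of $s$ states reachable from $x$ by fewer than $s$ letters. The first $s$ states of a breadth-first search will do. Also fix a letter $a$ and a state $h$ with two preimages under $a$.

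A *local move* is the word $w_{x,y}$, where the *source* $x$ is uniform in $Q$ and the *target* $y$ is uniform in $Z_x$. A *round* is generated as follows, with all choices independent.

1. Concatenate $\lfloor n/s\rfloor$ local moves, followed by $a\,w_{h,z}$ for a uniform $z\in Q$. This word has length between $1$ and $2n$.
2. Choose a cutoff $c$ uniformly from $\{1,\dots,4n\}$. Keep the first $c$ letters, or the whole word if it is shorter.

Call the round *uncut* if $c>2n$. This event has probability $1/2$.

Consider an infinite sequence of independent rounds, and let $W_j$ be the product of the first $j$. The cutoffs have the following property. Given everything that has happened up to the reading of a letter, the current round ends at that letter with probability at least $1/(4n)$.

For a pair $f$ of distinct states, define

$$\psi_j(f)=\Pr[fW_j\text{ is an edge}].$$

### 6.2. Few pairs survive

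The next lemma builds on an observation of Behague and Johnson [2]: a state with two preimages can be moved to any chosen position.

**Lemma 8.** *For $1\le j\le N$, we have $\sum_f\psi_j(f)\le4n^2/j$.*

*Proof.* Let $e(W)$ be the number of edges inside $QW$. For $0\le i<j$, prepend an independent round $V$ to $W=W_i$. Then $VW$ is distributed as $W_{i+1}$, and $QVW\subseteq QW$. In particular, $\mathbb E\,e(W_i)$ is nonincreasing in $i$.

Suppose that $V$ is uncut and ends with $a\,w_{h,z}$. The state $y=zW$ has two preimages under $a\,w_{h,z}W$. By (F), no state forming an edge with $y$ lies in the image of this word. Hence no such state lies in $QVW$.

Given $W$, each $y\in QW$ equals $zW$ with probability at least $1/n$. The degrees of the edge graph on $QW$ sum to $2e(W)$. Therefore

$$\mathbb E|QW_i|-\mathbb E|QW_{i+1}|\ge\mathbb E\,e(W_i)/n.$$

Summing over $i<j$ gives $\mathbb E\,e(W_j)\le n^2/j$. By (F), each edge is the image of at most four pairs under $W_j$. ∎

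### 6.3. Intervals of levels that are rarely crossed

Call a level in $\{1,\dots,T\}$ *weak* if every pair $f$ at that level has $\psi_b(f)<1/4$. By Lemma 8, at most $16n^2/b\le T/4$ levels are not weak.

Put

$$G=8n+2nb,\qquad \Gamma=2KG=O(Kn^3/T).$$

Take $\lfloor T/\Gamma\rfloor$ disjoint intervals of $\Gamma$ consecutive levels in $\{1,\dots,T\}$. Call such an interval a *barrier* if at least half its levels are weak. There are at least $T/(2\Gamma)-1$ barriers.

A word *crosses* a barrier $J$ if, as the word is read, the level of some pair is above $J$ at one time and below $J$ at a later time.

**Lemma 9.** *The word $W_N$ crosses a given barrier with probability at most $n^{-2}$.*

*Proof.* Fix a starting pair, and follow it from the first time its level is above the barrier. List $KG$ weak levels of the barrier in decreasing order. Split them into $K$ consecutive groups of size $G$.

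Consider a group $j_1>\dots>j_G$. Condition on the history up to the first arrival at $j_1$, without revealing whether the round ends at that moment. Let $E$ be the event that the pair subsequently gets below $j_G$ within the first $T$ letters of the process. We show that $E$ has conditional probability at most $1/2$.

On $E$, the pair visits each of $j_1,\dots,j_{8n}$. The probability that all these first visits occur and that no round ends at any of them is at most

$$(1-1/(4n))^{8n}\le e^{-2}.$$

Otherwise, consider the first of these visits at which a round ends. The pair then has a weak level that is at least $j_G+2nb$. During the next $b$ rounds, its level stays at least $j_G\ge1$. If its level after those rounds exceeds $2T$, then (1) rules out $E$. Thus $E$ requires the pair to be an edge after these $b$ fresh rounds. This has probability less than $1/4$, because the level was weak.

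The conditional probability of $E$ is therefore at most $e^{-2}+1/4<1/2$. A crossing must pass all $K$ groups. A union bound over starting pairs gives probability at most $n^22^{-K}\le n^{-2}$. ∎

### 6.4. Many pairs survive

**Lemma 10.** *Let $J_1<J_2<J_3$ be barriers, and let $\Lambda=[\min J_1,\max J_3]$. Then*

$$\sum_{f:\ \ell(f)\in\Lambda}\psi_M(f)\ge s/16.$$

*Proof.* With probability at least $1/2$, the word $U=W_N$ crosses neither $J_1$ nor $J_3$. Fix such a word. We first show that some pair keeps its level in $\Lambda$ throughout $U$.

The set $QU$ contains a pair of level greater than $2T$. If $U$ is not injective, this follows from (F) and $|QU|\ge n/2$. If $U$ is injective, then $QU=Q$, and we apply (F) to the letter $a$ instead.

By Lemma 3, this pair is merged by a product of words $wU$ with $|w|<n$. Consider the first factor $wU$ after which its level is below $J_3$. Just after the prefix $w$ of that factor, its level is at least $\min J_3-n>\max J_1$. So this copy of $U$ takes a pair from above $J_1$ to below $J_3$. As $U$ crosses neither barrier, the level stays in $\Lambda$ throughout.

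There are fewer than $n^2/2$ pairs. Hence some fixed pair keeps its level in $\Lambda$ for $N$ rounds with probability at least $n^{-2}$.

It follows that some pair $f=\{x,y\}$ keeps its level in $\Lambda$ for $2M$ rounds with probability at least $1/2$. Otherwise, independence of the rounds would bound the corresponding probability for $N=2MK$ rounds by $2^{-K}<n^{-2}$.

Next we show that $fW_M$ is spread over many pairs. Say that a local move *hits* $x$ if it belongs to an uncut round and its source is the current image of $x$. Given the earlier rounds, each round contains a hit with probability at least

$$\tfrac12\left(1-(1-1/n)^{\lfloor n/s\rfloor}\right)\ge\frac1{8s}.$$

Let $\mathcal H$ be the event that a hit occurs in the first $M=12s$ rounds. Then $\Pr[\mathcal H]\ge1-e^{-3/2}>3/4$.

Condition on which move is the first hit, and on all random choices except the target of that move. The target is uniform on $s$ states. The rest of $W_M$ is a fixed word, under which each state has at most two preimages. Thus $xW_M$ takes any given value with conditional probability at most $2/s$. For every pair $f'$, it follows that

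$$\Pr[\mathcal H\text{ and }fW_M=f']\le4/s.$$

With probability at least $1/4$, the event $\mathcal H$ occurs and the level of $f$ stays in $\Lambda$ for $2M$ rounds. Every pair with level in $\Lambda$ is an edge. The last $M$ rounds are independent of the first $M$, so

$$\frac14\le\frac4s\sum_{f':\ \ell(f')\in\Lambda}\psi_M(f').$$

This proves the lemma. ∎

### 6.5. Conclusion

Group the barriers into consecutive triples. Since $T/\Gamma\to\infty$, this gives at least $T/(7\Gamma)$ disjoint intervals $\Lambda$ for large $n$. Lemmas 8 and 10 yield

$$\frac{T}{7\Gamma}\cdot\frac{s}{16}\le\sum_f\psi_M(f)\le\frac{n^2}{3s}.$$

Thus $Ts^2=O(n^2\Gamma)$. Substituting $s=\Omega(T/(nK))$ and $\Gamma=O(Kn^3/T)$ gives

$$T^4=O(n^7K^3),$$

with an implied constant independent of $C$. This contradicts the definition of $T$ when $C$ is large enough. Hence some word of length at most $3T$ merges three states, which proves Theorem 2. ∎

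## References

1. *The triple rendezvous time of a synchronizing automaton can be ⌊4n/3⌋*, arXiv:2609.19173 (2026).
2. N. C. Behague and J. R. Johnson, *Synchronizing times for k-sets in automata*, arXiv:2008.12166.
3. M. Berlinkov and M. Szykuła, *Algebraic synchronization criterion and computing reset words*, Information Sciences 369 (2016); arXiv:1412.8363.
4. B. Bollobás, *On generalized graphs*, Acta Math. Acad. Sci. Hungar. 16 (1965), 447–452.
5. J. Černý, *Poznámka k homogénnym experimentom s konečnými automatmi*, Mat.-Fyz. Časopis 14 (1964), 208–216.
6. P. Frankl, *An extremal problem for two families of sets*, European J. Combin. 3 (1982), 125–127.
7. F. Gonze and R. M. Jungers, *On the synchronizing probability function and the triple rendezvous time for synchronizing automata*, SIAM J. Discrete Math. 30 (2016); arXiv:1410.4034.
8. F. Gonze, R. M. Jungers and A. N. Trahtman, *A note on a recent attempt to improve the Pin–Frankl bound*, Discrete Math. Theor. Comput. Sci. 17 (2015), 307–308.
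9. Y. O. Hamidoune, *An isoperimetric method in additive theory*, J. Algebra 179 (1996), 622–630.
10. J. H. B. Kemperman, *On complexes in a semigroup*, Indag. Math. 18 (1956), 247–254.
11. J.-É. Pin, *On two combinatorial problems arising from automata theory*, Ann. Discrete Math. 17 (1983), 535–548.
12. Y. Shitov, *An improvement to a recent upper bound for synchronizing words of finite automata*, J. Autom. Lang. Comb. 24 (2019), 367–373.
13. M. Szykuła, *Improving the upper bound on the length of the shortest reset word*, STACS 2018, article 56.
14. M. Szykuła, *Synchronizing automata: open problems*, EPTCS 451 (2026), 33–47; arXiv:2608.24245.
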